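\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\sX}{\mathscr X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\CH}{\operatorname{CH}}
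\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}

\title[Degree of irrationality of Calabi--Yau double covers]
{Degree of Irrationality of Calabi--Yau Double Covers of Fano Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a very general member of one of the $105$ families of complex
Fano threefolds, and let $X$ be its double cover branched along a very
general divisor in $|-2K_Z|$. We prove that the degree of irrationality of
$X$ is $4$ for nine families and at most $3$ for all the others. Thus a
simply connected Calabi--Yau threefold need not be birational to a double
or triple cover of $\PP^3$. We also show that a very general intersection
of four quadrics in $\PP^7$ has degree of irrationality $4$.
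\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{degree of irrationality} $\irr(X)$ of an $n$-dimensional variety
$X$ is the least degree of a dominant rational map
$X\dashrightarrow\PP^n$; see \cite{HM}. Most known lower bounds come from
canonical forms that separate points, as in the computation for
hypersurfaces of large degree \cite{BCD,BDELU}.

By a \emph{Calabi--Yau threefold} we mean a simply connected smooth
complex projective threefold with trivial canonical bundle. Such a
threefold has $\irr(X)\geq2$, and $\irr(X)\geq3$ if it has no birational
involution. A cubic extension need not be Galois, however, and Chen and
Martin single out bounds beyond three as a basic difficulty of the subject
\cite[Introduction]{CM}. For abelian varieties, Alzati--Pirola \cite{AP}
and Martin \cite{Martin} obtained such bounds from holomorphic one-forms
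and from the group law. A Calabi--Yau threefold has neither.

Chen and Stapleton bounded the degree of irrationality of Fano
hypersurfaces by means of Koll\'ar's degeneration to characteristic $p$
\cite{CS,Kollar95}. To exclude maps of degree three, they take $p\geq5$
and use differential forms that separate six points. This requires large
dimension: their first new example is a hypersurface in $\PP^{35}$. They
also proved that the degree of irrationality of Calabi--Yau threefolds
cannot increase under smooth specialization \cite[Proposition~C]{CS}. To
our knowledge, it has remained open whether any Calabi--Yau threefold
satisfies $\irr(X)\geq4$.

We answer this question within a classical class of examples. If $Z$ is a
smooth Fano threefold, the double cover of $Z$ branched along a smooth
member of $|-2K_Z|$ is a Calabi--Yau threefold. We use the customary
numbering of the $105$ families of Fano threefolds \cite{IP,MM}; the
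families that concern us are recalled in Subsection~\ref{subsec:fano}.

\begin{theorem}\label{thm:main}
Let $Z$ be a very general member of a family of smooth complex Fano
threefolds, and let $X\to Z$ be the double cover branched along a very
general divisor in $|-2K_Z|$. Then $\irr(X)=4$ if $Z$ belongs to one of
the families
\begin{equation}\label{eq:nine}
 1.4,\quad 1.5,\quad 1.7,\quad 1.12,\quad 1.13,\quad
 2.6,\quad 2.8,\quad 2.11,\quad 3.1,
\end{equation}
and $\irr(X)\leq3$ otherwise.
\end{theorem}

The same proof applies to three complete families of Calabi--Yau
threefolds of Picard number one.

\begin{corollary}\label{cor:ci}
Let $X$ be a very general complete intersection of type $(2,2,2,2)$ in
$\PP^7$, of type $(3,4)$ in $\PP(1,1,1,1,1,2)$, or of type $(4,4)$ in
$\PP(1,1,1,1,2,2)$. Then $\irr(X)=4$.
\end{corollary}

We outline the argument.

For the lower bound, we reduce the equation $y^2=g$ of $X$ modulo two. The
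result is an inseparable double cover $Y$ of a Fano threefold $Z_0$, and
Koll\'ar's construction attaches a regular two-form to each hyperplane
section of $Y$. The fibers of a map $X\dashrightarrow\PP^3$ are rationally
equivalent to one another. We specialize the generic fiber as a
zero-cycle, as in the method of Voisin, Colliot-Th\'el\`ene--Pirutka and
Totaro for stable irrationality \cite{Voisin,CTP1,Totaro}, and pair it
with these two-forms. For a map of degree at most three, this leaves two
possibilities. Either the specialized fiber spans a trisecant line of $Y$,
or the specialized map is the inseparable cover $Y\to Z_0$ itself. In the
second case $Z_0$ is ruled; see Section~\ref{sec:obstruction}.

In each of the nine families we then find a threefold $Z_0$ for which both
possibilities are excluded (Section~\ref{sec:char2}). It is an
intersection of quadrics not covered by lines, which excludes the first.
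To exclude the second, we use a non-ruled surface fixed by an involution
of $Z_0$ for six families, and Ciurca's theorem on cubic threefolds
\cite{Ciurca} for the other three.

The upper bounds come from linear projections and from del Pezzo
fibrations; see Section~\ref{sec:upper}.

\begin{remark}
Our method does not decide whether a very general quintic threefold, or a
very general intersection of two cubics in $\PP^5$, has a map of degree
three to $\PP^3$. For the quintic, the analogous degeneration $y^5=g$ in
characteristic five has double points, and the projection from one of them
has degree three.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}\label{subsec:conventions}

Throughout, $k$ is an algebraically closed field of characteristic two.
For a finitely generated field $M$ over $k$, we write
$\Omega^q_M=\Omega^q_{M/k}$. A variety is \emph{ruled} if it is birational
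to a product $B\times\PP^1$. An \emph{intersection of quadrics} is a
projective scheme cut out scheme-theoretically by quadratic forms.

The degree of irrationality does not change under an extension of
algebraically closed ground fields. Consider a family of complex varieties
defined by equations with variable coefficients. All members whose
coefficients are algebraically independent over $\Q$ have the same degree
of irrationality, namely that of the geometric generic member over $\Q$.
This is the value for a \emph{very general} member.

\subsection{The irrational Fano threefolds}\label{subsec:fano}

The general member of a family of Fano threefolds is rational, except for
the nine families \eqref{eq:nine} and the eight families
\begin{equation}\label{eq:eight}
 1.1,\quad 1.2,\quad 1.3,\quad 1.11,\quad 2.1,\quad 2.2,\quad 2.3,\quad 2.5.
\end{equation}
For this fact and the descriptions below, see \cite[Chapter~12]{IP} and
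\cite[Section~2]{HT}.

Six of the nine families have a common description. Let $T$ be the variety
in Table~\ref{tab:six}, in its linear, Pl\"ucker, Veronese or Segre
embedding. The general member is the intersection of the projective cone
over $T$ with general hypersurfaces of degrees $d_1,\dots,d_r$ and one
more general quadric. The last column gives the dimension of the family of
lines through a general point of $T$.

\begin{table}[ht]
\centering
\begin{tabular}{lllcc}
\toprule
No. & General member & $T$ & $(d_i)$ & Lines\\
\midrule
1.4 & three quadrics in $\PP^6$ & $\PP^5$ & $(2,2)$ & $4$\\
1.5 & Gushel--Mukai threefold & $\Gr(2,5)$ & $(1,1,1)$ & $3$\\
1.12 & quartic double solid & $v_2(\PP^3)$ & -- & none\\
2.6 & $(2,2)$-divisor in $\PP^2\times\PP^2$ & $\PP^2\times\PP^2$ & $(1)$ & $1$\\
2.8 & double cover of $T$ & $\Bl_p\PP^3\subset\PP^3\times\PP^2$ & -- & $0$\\
3.1 & double cover of $T$ & $\PP^1\times\PP^1\times\PP^1$ & -- & $0$\\
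\bottomrule
\end{tabular}
\medskip
\caption{Six of the nine families.}\label{tab:six}
\end{table}

Family 1.13 consists of cubic threefolds, and family 1.7 of the sections
of $\Gr(2,6)$ by five hyperplanes. Family 2.11 consists of the blow-ups of
cubic threefolds along a line $\ell$, that is, of the divisors of bidegree
$(2,1)$ in $\Bl_\ell\PP^4\subset\PP^4\times\PP^2$. We embed the cubic by
$\cO(2)$, and the other two by the Pl\"ucker and Segre embeddings. In all
nine cases $\omega_Z\simeq\cO_Z(-1)$, and every divisor in $|-2K_Z|$ is
cut out by a quadric.

Families 1.1, 1.2, 1.3 and 1.11 consist respectively of sextic double
solids, quartics, intersections of a quadric and a cubic, and sextics in
$\PP(1,1,1,2,3)$. Family 2.2 consists of the double covers of
$\PP^1\times\PP^2$ branched in bidegree $(2,4)$. The members of 2.1, 2.3
and 2.5 are the blow-ups of members of 1.11, 1.12 and 1.13 along the base
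curve of a pencil in $|-\frac12K|$.

\subsection{Koll\'ar's inseparable double covers}\label{subsec:kollar}

Let $Z\subset\PP^N_k$ be a smooth threefold which is an intersection of
quadrics and is not a linear space. For a quadratic form $g$, let
\[
 Y_g\subset\PP^{N+1}_k
\]
be the divisor $y^2=g$ in the cone over $Z$. It avoids the vertex, it is
an intersection of quadrics, and the projection $\rho:Y_g\to Z$ is finite
and flat of degree two. Since the transition functions of $\cO_Z(2)$ are
squares, $dg$ is a well-defined section of $\Omega^1_Z(2)$.

The results of this subsection are due to Koll\'ar \cite[V.5]{Kollar96},
and the statement on zero-cycles to Totaro \cite{Totaro} and
Colliot-Th\'el\`ene--Pirutka \cite{CTP2}. We give the proofs because the
usual hypothesis, separation of $3$-jets, can fail for $\cO_Z(2)$.

\begin{lemma}\label{lem:critical}
Let $g$ be general. At each zero of $dg$ there are local coordinates on
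$Z$ in which
\begin{equation}\label{eq:normal-form}
 g=a^2+x_1x_2+b,
\end{equation}
where $a$ is a regular function, $b\in\fm^3$, and the coefficient of
$x_3^3$ in $b$ is nonzero.
\end{lemma}

\begin{proof}
Let $G$ be the space of quadratic forms. Since $G$ separates $1$-jets on
$Z$, the pairs $(z,g)$ with $dg(z)=0$ form a vector bundle $I$ over $Z$
with $\dim I=\dim G$. At such a pair we can write $g=a^2+q+b$, with
$b\in\fm^3$ and with $q=0$ or $q=x_1x_2$. The algebra
\[
 \cO_{Z,z}\big/\bigl((\partial_1g,\partial_2g,\partial_3g)+\fm^3\bigr)
\]
has length at least four if $q=0$. If $q=x_1x_2$, it is
$k[x_3]/(cx_3^2,x_3^3)$, where $c$ is the coefficient of $x_3^3$ in $b$.
Thus \eqref{eq:normal-form} holds exactly when the length is at most two,
which is an open condition on $I$. It suffices to find one pair satisfying
it, for then the remaining pairs cannot dominate $G$.

Fix $z\in Z$. Since $Z$ is not linear, some tangent line at $z$, with
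direction $\xi$, is not contained in $Z$. Choose a quadric containing $Z$
but not this line. In affine coordinates centered at $z$, its equation is
$Q_1+Q_2$ with $Q_i$ homogeneous of degree $i$ and $Q_2(\xi)\neq0$. Choose
linear functions $x_1,x_2,x_3$ that are local coordinates on $Z$ and
satisfy $x_1(\xi)=x_2(\xi)=0$. The quadratic polynomial $x_1x_2+x_3Q_1$
equals $x_1x_2+x_3Q_2$ on $Z$, so it has the form \eqref{eq:normal-form}.
\end{proof}

\begin{proposition}\label{prop:kollar}
Let $g$ be as in Lemma~\ref{lem:critical}. Then $Y=Y_g$ is integral with
isolated singularities, and the blow-up $\sigma:\widetilde Y\to Y$ of its
singular points is smooth. Moreover, the following hold.
\begin{enumerate}[(i)]
\item For every field $M\supset k$, the map
$\sigma_*:\CH_0(\widetilde Y_M)\to\CH_0(Y_M)$ is bijective.
\item There is an injection
$\sigma^*\rho^*\omega_Z(2)\hookrightarrow\Omega^2_{\widetilde Y}$. If
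$\eta$ is a nonzero rational section of its image, then
\begin{equation}\label{eq:kernel}
 \{f\in k(Y)\mid \eta\wedge df=0\}=k(Z).
\end{equation}
\item If $\omega_Z(2)$ is ample, then $Y$ is not ruled.
\end{enumerate}
\end{proposition}

\begin{proof}
The section $dg$ has finitely many zeros. Hence $g$ is not a square, $Y$
is integral, and $Y$ is smooth outside these zeros. Over a zero, replacing
$y$ by $y+a$ gives the local equation $y^2=x_1x_2+b$. The exceptional
divisor of the blow-up is the quadric cone $y^2=x_1x_2$ in $\PP^3$. It is
a Cartier divisor, so $\widetilde Y$ is smooth along it except possibly at
its vertex. In the chart $y=x_3y'$, $x_1=x_3x_1'$, $x_2=x_3x_2'$, the
equation of $\widetilde Y$ has a nonzero linear term in $x_3$. So
$\widetilde Y$ is smooth at the vertex too.

Over any field containing $k$, every zero-cycle on the quadric cone is
rationally equivalent to a multiple of the vertex. A proper morphism all
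of whose fibers are universally $\CH_0$-trivial induces a bijection on
$\CH_0$ over every field \cite[Proposition~1.8]{CTP1}. This proves (i).

On $Y$ we have $\sum\partial_ig\,dx_i=d(y^2)=0$. Therefore
\[
 \eta_0=\frac{dx_2\wedge dx_3}{\partial_1g}
       =\frac{dx_1\wedge dx_3}{\partial_2g}
       =\frac{dx_1\wedge dx_2}{\partial_3g}
\]
is regular on the smooth locus of the chart. These local forms transform
like generators of $\omega_Z(2)$, so they define the required map over the
smooth locus of $Y$. At the generic point of an exceptional divisor, $x_1$
is a uniformizer, $\partial_2g/x_1$ is a unit, and $v=x_3/x_1$ is regular.
There $\eta_0$ is a unit times $dx_1\wedge dv$. Hence the map extends to
$\widetilde Y$.

Suppose that $\partial_3g\neq0$. Then $dx_1,dx_2,dy$ is a basis of
$\Omega^1_{k(Y)}$, and the differentials of elements of $k(Z)$ lie in the
span of $dx_1,dx_2$. For $f=f_0+f_1y$ with $f_i\in k(Z)$, we get
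$\eta_0\wedge df=f_1\,\eta_0\wedge dy$. This proves \eqref{eq:kernel}.

Finally, a smooth proper variety whose sheaf of two-forms contains a big
line bundle is not separably uniruled \cite[Lemma~V.5.1]{Kollar96}. This
gives (iii).
\end{proof}

\subsection{Zero-cycles and differential forms}\label{subsec:trace}

Let $L/M$ be a finite, possibly inseparable, extension of finitely
generated fields of transcendence degree $n$ over $k$. Duality identifies
$\Omega^n_L$ with $\operatorname{Hom}_M(L,\Omega^n_M)$, and evaluation at
$1$ is a \emph{nonzero} $M$-linear map $\tr:\Omega^n_L\to\Omega^n_M$. The
trace $\tr:\Omega^q_L\to\Omega^q_M$ is the $M$-linear map determined by
\begin{equation}\label{eq:projection}
 \tr(\alpha)\wedge\beta=\tr(\alpha\wedge\beta)
 \qquad(\beta\in\Omega^{n-q}_M).
\end{equation}

\begin{proposition}[Chatzistamatiou--R\"ulling]\label{prop:pairing}
Let $V$ be a smooth projective variety over $k$, let
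$\alpha\in H^0(V,\Omega^2_V)$, and let $M/k$ be finitely generated. For a
closed point $P\in V_M$, put
\[
 \langle P,\alpha\rangle=\tr_{M(P)/M}(P^*\alpha)\in\Omega^2_M .
\]
This defines a homomorphism $\CH_0(V_M)\to\Omega^2_M$, which vanishes on
the image of $\CH_0(V)$.
\end{proposition}

\begin{proof}
Let $U$ be a smooth variety with function field $M$. Cycles on $U\times V$
act on Hodge cohomology through their rational equivalence classes, and
the push-forward along a finite morphism is the trace; see
\cite[Sections~2.2, 3.1 and~3.2]{CR}. Shrinking $U$ gives the first
assertion. The second holds because $\alpha$ pulls back to zero at a
$k$-point.
\end{proof}

\section{The obstruction to cubic maps}\label{sec:obstruction}

In this section $O$ is a complete discrete valuation ring with residue
field $k$ and fraction field $K$ of either characteristic. We say that a
threefold over $\overline K$ \emph{specializes} to an integral threefold
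$Y$ if the two are the geometric generic fiber and the special fiber of a
flat projective $O$-scheme $\sX$. The geometric generic fiber is always
assumed integral.

\subsection{Specialization of the generic fiber}

Put $L=k(Y)$. A subfield $M\subset L$ of finite index containing $k$
determines a closed point $x\in Y_M$ with residue field $L$, lying over
the generic point of $Y$. We call it the \emph{tautological point}.

Part (i) of the next lemma is the argument of Chen--Stapleton
\cite[Theorem~1.1]{CS}. For $e=1$, part (ii) is the usual specialization
of a decomposition of the diagonal \cite{Voisin,CTP1}. An obstruction of
Martin generalizing such decompositions is announced in
\cite[Introduction]{CM}.

\begin{lemma}\label{lem:specialization}
Suppose that $X$ specializes to $Y$ and has a dominant rational map of
degree $e$ to $\PP^3$. Then there is a subfield $k\subset M\subset L$ of
finite index such that
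\begin{enumerate}[(i)]
\item $M$ is the function field of a ruled threefold;
\item there is an effective zero-cycle of degree $e$ on $Y_M$ which
contains the tautological point and whose class comes from $\CH_0(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a finite extension of $O$, which does not change $Y$, the map is
defined over $K$. Put $E=K(\PP^3)\subset F=K(\sX_K)$. The local ring of
$\sX$ at the generic point of $Y$ is a discrete valuation ring $O_F$ of
$F$ with residue field $L$. Let $O_E=O_F\cap E$, and let $M$ be its
residue field. Then $[L:M]\leq e$, so $M$ has transcendence degree three
over $k$.

It follows that $O_E$ is the local ring of a prime divisor on a normal
birational model of $\PP^3_O$ \cite[Lemma~2.22]{Kollar13}. This divisor is
either birational to $\PP^3_k$ or exceptional over the regular scheme
$\PP^3_O$. In the latter case it is ruled by Abhyankar's theorem
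\cite[Theorem~VI.1.2]{Kollar96}. This proves (i).

The graph of the map is a three-dimensional cycle on $\PP^3\times\sX_K$.
Its generic fiber over $\PP^3$ is a closed point $\xi\in\sX_E$ with
residue field $F$. In the decomposition
\[
 \CH_3(\PP^3\times\sX_K)=\bigoplus_{i=0}^3\,[\PP^i]\times\CH_{3-i}(\sX_K),
\]
only the summand $i=3$ survives over the generic point of $\PP^3$. Hence
$[\xi]=c_E$ for some $c\in\CH_0(\sX_K)$.

Apply the specialization homomorphism $\CH_0(\sX_E)\to\CH_0(Y_M)$ of the
proper $O_E$-scheme $\sX\times_OO_E$ \cite[Section~20.3]{Fulton}. It sends
$c_E$ to the base change of the specialization of $c$, which lies in
$\CH_0(Y)$. The closure of $\xi$ is finite and flat of degree $e$ over
$O_E$, so its special fiber is an effective cycle of degree $e$. The
natural morphism $\Spec O_F\to\sX\times_OO_E$ sends the generic point to
$\xi$ and the closed point to $x$. Thus this cycle contains $x$.
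\end{proof}

\subsection{The trisecant line}

\begin{definition}\label{def:admissible}
A smooth threefold $Z\subset\PP^N_k$ with $\omega_Z\simeq\cO_Z(-1)$ is
\emph{admissible} if it is an intersection of quadrics, is not covered by
lines, and is not ruled.
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $Z$ be admissible, and let $g$ be a general quadratic form. If $X$
specializes to $Y_g$, then $\irr(X)\geq4$.
\end{theorem}

\begin{proof}
Put $Y=Y_g$ and $L=k(Y)$. Suppose that $X$ has a dominant rational map of
degree $e\leq3$ to $\PP^3$, and let $M$ be given by
Lemma~\ref{lem:specialization}. Since $\omega_Z(2)\simeq\cO_Z(1)$,
Proposition~\ref{prop:kollar}(iii) shows that $M\neq L$. So $[L:M]$ is two
or three, and the cycle of Lemma~\ref{lem:specialization}(ii) has the form
\[
 x+x',\qquad \deg x'=e-[L:M]\leq1 .
\]
Here $x'$ is zero or an $M$-rational point.

The point $x$ lies in the smooth locus of $Y_M$, and we regard it as a
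point of $\widetilde Y_M$. If $x'\neq0$, we lift it to an $M$-point
$\tilde x'$ of $\widetilde Y_M$. This is possible even when $x'$ is
singular, since it is then defined over $k$. If $x'=0$, put $\tilde x'=0$.
By Proposition~\ref{prop:kollar}(i), the class of $x+\tilde x'$ comes from
$\CH_0(\widetilde Y)$. Proposition~\ref{prop:pairing} gives
\begin{equation}\label{eq:relation}
 \langle x,\alpha\rangle+\langle\tilde x',\alpha\rangle=0
 \qquad\text{for all }\alpha\in
 H^0(\widetilde Y,\Omega^2_{\widetilde Y})\otimes_kM,
\end{equation}
where the pairing is extended $M$-linearly.

By Proposition~\ref{prop:kollar}(ii), each linear form $s$ on
$\PP^{N+1}_M$ defines such a form $\alpha_s$. Fix a linear form $s_0$ over
$k$ which is not identically zero on $Y$, and let $\eta\in\Omega^2_L$ be
the value of $\alpha_{s_0}$ at the generic point. Write $s(x)\in L$ for
the value of $s/s_0$ at $x$. Then
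$\langle x,\alpha_s\rangle=\tr(s(x)\eta)$. If $s$ vanishes at $x'$, then
$\langle\tilde x',\alpha_s\rangle=0$. Consider the $M$-vector space
\[
 V=\{s(x)\mid s\text{ vanishes on the support of }x'\}\subset L .
\]
Equation \eqref{eq:relation} gives
\begin{equation}\label{eq:trace-zero}
 \tr(f\eta)=0\qquad\text{for all }f\in V.
\end{equation}

Suppose first that $\eta\wedge da=0$ in $\Omega^3_L$ for every $a\in M$.
Then $M\subset k(Z)$ by \eqref{eq:kernel}. Since $[L:k(Z)]=2$ and
$[L:M]\leq3$, we obtain $M=k(Z)$. By
Lemma~\ref{lem:specialization}(i), $Z$ is ruled, a contradiction.

So there is an $a\in M$ for which $\eta\wedge da$ generates $\Omega^3_L$
over $L$. The $M$-linear map
\[
 L\longrightarrow\Omega^3_M,\qquad f\longmapsto\tr(f\eta\wedge da),
\]
is then nonzero. By \eqref{eq:projection} and \eqref{eq:trace-zero}, it
vanishes on $V$. Hence $\dim_MV\leq[L:M]-1$.

Let $\Lambda\subset\PP^{N+1}_M$ be the linear span of the support of
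$x+x'$, which is a reduced scheme of length $e\geq2$. The linear forms
vanishing on this scheme have codimension $\deg x'+\dim_MV$. Therefore
\[
 \dim\Lambda=\deg x'+\dim_MV-1\leq e-2 .
\]
Thus $e=3$, and $\Lambda$ is a line meeting $Y_M$ in length at least
three. As $Y$ is an intersection of quadrics, $\Lambda\subset Y_M$. The
line $\Lambda$ avoids the vertex of the cone, so $\rho(\Lambda)$ is a line
in $Z_M$. It contains $\rho(x)$, which lies over the generic point of $Z$.
Hence $Z$ is covered by lines, again a contradiction.
\end{proof}

\section{Fano threefolds in characteristic two}\label{sec:char2}

We now construct admissible threefolds. The main point is that they are
not ruled. In characteristic two this does not follow formally from
irrationality, because a unirational surface need not be rational. We use
the Enriques classification, valid in every characteristic: a smooth
projective surface which is not ruled has a nonzero pluricanonical form,
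and its minimal model has nef canonical class.

\subsection{Threefolds birational to a cubic}

\begin{lemma}\label{lem:cubic}
A smooth cubic threefold $C$ over $k$ is not ruled.
\end{lemma}

\begin{proof}
Suppose that $C$ is birational to $B\times\PP^1$, with $B$ a smooth
projective surface. We have $\Pic(C)=\Z\cdot\cO_C(1)$ and
$H^0(C,\Omega^2_C)=0$ \cite{Deligne}. The map $C\dashrightarrow B$ is
separable, so $\omega_B$ pulls back to a rank-one subsheaf of
$\Omega^2_C$. Its saturation is a line bundle $\cO_C(m)$, and $m<0$. Hence
$B$ has no pluricanonical forms and is ruled. The Albanese variety of $C$
is trivial, so $B$ is rational, and then so is $C$. But Ciurca proved that
a smooth cubic threefold over any field is irrational
\cite[Theorem~A]{Ciurca}.
\end{proof}

The next lemma is classical over $\C$ and goes back to Fano and
Iskovskikh; see \cite{Puts}. We check that it holds in any characteristic.

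\begin{lemma}\label{lem:pfaffian}
Over an algebraically closed field, a general section of $\Gr(2,6)$ by
five hyperplanes is birational to a smooth cubic threefold.
\end{lemma}

\begin{proof}
Let $A$ be a general five-dimensional space of alternating forms on a
six-dimensional space $V$. The section $Z$ parametrizes the planes
$U\subset V$ that are isotropic for all forms in $A$. Let
$C\subset\PP(A)$ be the Pfaffian cubic. The Pfaffian hypersurface in
$\PP^{14}$ is smooth away from the eight-dimensional locus of forms of
rank two, which $\PP(A)$ avoids. By Bertini's theorem, $Z$ and $C$ are
smooth and irreducible. We have $\PP^1$-bundles
\[
 P_Z=\{(U,[v])\mid v\in U\}\to Z,\qquad
 P_C=\{([a],[v])\mid a(v,\cdot)=0\}\to C .
\]

Let $D\subset\PP(V)$ be the locus where the map $A\to(V/\langle
v\rangle)^\vee$, $a\mapsto a(v,\cdot)$, has corank exactly one. The pairs
$(A,[v])$ of positive corank form an irreducible variety, which dominates
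the space of all $A$ and whose general point has corank one. So $D$ is
nonempty. Over $D$ the kernel and the cokernel are line bundles, and
therefore both $P_C\to\PP(V)$ and $P_Z\to\PP(V)$ are isomorphisms over
$D$. In particular $D$ is an integral fourfold.

For a general hyperplane $H\subset\PP(V)$, the threefold $D\cap H$ is
integral, and it is dense in the preimages of $H$ in $P_Z$ and in $P_C$.
Each preimage contains a rational section of its $\PP^1$-bundle. Hence $Z$
and $C$ are both birational to $D\cap H$.
\end{proof}

\subsection{Separable double covers}

From now on $k_0=\overline{\mathbf F}_2$, and $k$ is an algebraic closure
of $k_0((t))$.

\begin{proposition}\label{prop:nonruled}
Let $W\subset\PP^N_{k_0}$ be a smooth rational threefold which is an
intersection of quadrics and satisfies $\omega_W\simeq\cO_W(-2)$. Let $h$
and $f$ be general forms over $k_0$ of degrees one and two. Then the
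divisor
\begin{equation}\label{eq:artin-schreier}
 Z:\quad u^2+thu=f
\end{equation}
in the cone over $W_k$ is smooth and is not ruled.
\end{proposition}

\begin{proof}
For $t=1$ the equation defines a general quadric section of the cone,
which is smooth by Bertini's theorem. Hence $Z$ is smooth.

We first show, following Totaro \cite{Totaro}, that $Z$ is not rational.
Over $k_0[[t]]$, it specializes to the inseparable cover $Y_f$ of $W$.
Since $\omega_W(2)$ is trivial, Proposition~\ref{prop:kollar} gives a
nonzero regular two-form $\eta$ on $\widetilde Y_f$. If $Z$ were rational,
Lemma~\ref{lem:specialization} would apply with $e=1$ and $M=k_0(Y_f)$.
Propositions~\ref{prop:kollar}(i) and~\ref{prop:pairing} would then give
$\eta=\langle x,\eta\rangle=0$, which is absurd.

Next consider the surface $R=Z\cap\{h=0\}$. It is the cover $u^2=f$ of the
smooth del Pezzo surface $S=W_k\cap\{h=0\}$. The dimension count of
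Lemma~\ref{lem:critical}, applied on $S$, shows that at each critical
point $f|_S$ equals $x_1x_2$ modulo squares and terms of order three. Thus
$R$ has only ordinary double points. By adjunction $\omega_R$ is trivial,
so the minimal resolution of $R$ has trivial canonical bundle, and $R$ is
not ruled. On the other hand $R$ is unirational, because
$k(R)\subset k(S)^{1/2}$. The involution
\[
 \iota:u\longmapsto u+th
\]
of $Z$ has quotient $W_k$ and fixes $R$ pointwise.

Suppose now that $k(Z)=k(B)(s)$ for a smooth projective surface $B$. Let
$v$ be the valuation of $k(Z)$ defined by $R$. The ruled residue theorem
\cite{Nagata,Ohm} says that, for a valuation of a simple transcendental
extension, the extension of residue fields is algebraic or is simple
transcendental over an algebraic extension. If $v$ were nontrivial on
$k(B)$, the residue field of its restriction would have transcendence
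degree at most one, and $R$ would be ruled. So $v$ is trivial on $k(B)$,
and restriction to $R$ embeds $k(B)$ in $k(R)$. In particular $B$ is
unirational. It is not rational, since $Z$ is not, and hence it is not
ruled. We may assume that $K_B$ is nef.

We claim that $\iota$ preserves $k(B)$; compare \cite{Nagata}. Compose
$\iota$ with the projection to obtain a separable dominant map
$B\times\PP^1\dashrightarrow B$. Its restriction to a general fiber
$\{b\}\times\PP^1$ is a morphism $\phi:\PP^1\to B$ such that $\phi^*T_B$
is generically generated by global sections. So all summands of
$\phi^*T_B$ have nonnegative degree. If $\phi$ is nonconstant, write it as
a power of Frobenius followed by a morphism $\phi_0$ with nonzero
differential. The summands of $\phi_0^*T_B$ also have nonnegative degree,
and one has degree at least two. Then $\deg\phi_0^*K_B<0$, a
contradiction. So $\phi$ is constant, which proves the claim.

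Since $\iota$ acts trivially on $k(R)$, it acts trivially on $k(B)$.
Therefore
\[
 k(B)\subset k(W)\subset k(B)(s).
\]
By L\"uroth's theorem, $W_k$ is birational to $B\times\PP^1$. As $W$ is
rational, a nonzero pluricanonical form on $B$ pulls back to a nonzero
section of $(\Omega^2_{\PP^3})^{\otimes m}$ for some $m>0$. There is no
such section.
\end{proof}

\subsection{Completion of the lower bound}

\begin{proposition}\label{prop:admissible}
For each of the nine families \eqref{eq:nine}, some choice of coefficients
in $k$ for the equations of Subsection~\ref{subsec:fano} defines an
admissible threefold.
\end{proposition}

\begin{proof}
We use the following count. A form of degree $d$ vanishing at a point $p$
must satisfy $d$ independent conditions to vanish on a given line through
$p$. Suppose that the lines through a general point of a variety form a
family of dimension $\lambda$, and take a general section by hypersurfaces
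of degrees $d_i$. Then the lines through a general point of the section
form a family of dimension at most $\lambda-\sum d_i$, and there are none
if this number is negative.

Consider first a family in Table~\ref{tab:six}. Let $W\subset T$ be a
general section of degrees $d_1,\dots,d_r$ over $k_0$. It is a smooth
threefold with $\omega_W\simeq\cO_W(-2)$. It is an intersection of
quadrics, because each $T$ is; note that $\Bl_p\PP^3$ is a linear section
of the Segre variety $\PP^3\times\PP^2$. It is also rational. For family
1.4, project from a line on $W$. For family 1.5, fix a hyperplane
$V_4\subset k_0^5$; the general fibers of
\begin{equation}\label{eq:grassmann}
 \Gr(2,5)\dashrightarrow\PP(V_4),\qquad U\longmapsto U\cap V_4,
\end{equation}
are three-dimensional linear spaces, so this map is birational on $W$. In
the other cases $W$ is toric or a $\PP^1$-bundle over $\PP^2$.

By the count and the last column of the table, only finitely many lines
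pass through a general point of $W$. The lines through a general point of
the cone over $W$ thus form a family of dimension at most one, and a
general quadric section of the cone is not covered by lines. This holds on
a dense open set of quadrics. That set contains the quadric
\eqref{eq:artin-schreier} for $t=1$, and hence for $t$ transcendental. The
threefold $Z$ of Proposition~\ref{prop:nonruled} is an intersection of
quadrics with $\omega_Z\simeq\cO_Z(-1)$, so it is admissible.

For families 1.7, 1.13 and 2.11, take a general member over $k$. It is
smooth, and it is not ruled by Lemmas~\ref{lem:cubic}
and~\ref{lem:pfaffian}. It remains to check the quadrics and the lines.

The Grassmannian $\Gr(2,6)$ is an intersection of quadrics with
$\lambda=4$, and we impose five linear equations. A cubic $\{F=0\}$
embedded by $\cO(2)$ contains no lines, and it is cut out on $v_2(\PP^4)$
by the quadrics $x_iF$. The variety $\Bl_\ell\PP^4$ is a linear section of
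the Segre variety $\PP^4\times\PP^2$. A divisor $\{F=0\}$ of bidegree
$(2,1)$ is cut out on it by the quadrics $u_jF$, where the $u_j$ are the
coordinates of $\PP^2$. The lines through a general point of
$\Bl_\ell\PP^4$ form a pencil in a fiber over $\PP^2$. Since $F$ has
degree two on them, a general $F$ through the point contains none of them.
\end{proof}

\begin{theorem}\label{thm:lower}
The threefolds $X$ of Theorem~\ref{thm:main} attached to the families
\eqref{eq:nine}, and the threefolds of Corollary~\ref{cor:ci}, satisfy
$\irr(X)\geq4$.
\end{theorem}

\begin{proof}
Let $Z_0$ be the admissible threefold given by
Proposition~\ref{prop:admissible}, and let $g$ be a general quadratic form
over $k$. Let $O$ be the ring of Witt vectors of $k$. Every element of $k$
has uncountably many lifts to $O$. We can therefore lift all coefficients
of $g$ and of the equations of $Z_0$, including those which are zero, to
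elements of $O$ that are algebraically independent over $\Q$.

The ambient variety is defined over $\Z$, and $Z_0$ is a smooth complete
intersection in its smooth locus. So the lifted equations define a smooth
projective $O$-scheme. Its double cover $y^2=\tilde g$, where $\tilde g$
is the lift of $g$, is flat over $O$ with special fiber $Y_g$. By
Theorem~\ref{thm:criterion}, the geometric generic fiber has degree of
irrationality at least four. By Subsection~\ref{subsec:conventions}, so
does the very general complex $X$.

For families 1.4, 1.13 and 1.12, the threefold $Y_g$ is a complete
intersection of type $(2,2,2,2)$, $(3,4)$ and $(4,4)$ respectively. It
lies in the smooth locus of the ambient space named in
Corollary~\ref{cor:ci}. Lift all coefficients of its equations to
algebraically independent elements of $O$. This gives a flat $O$-scheme,
and we conclude in the same way.
\end{proof}

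\section{Maps of small degree}\label{sec:upper}

We now work over $\C$. Let $Z$ be a general Fano threefold in its family,
and let $X$ be the double cover $y^2=g$, where $g\in H^0(Z,-2K_Z)$ is
general.

\subsection{Two constructions}

\begin{lemma}\label{lem:projection}
Let $X'\subset\PP^N$ be a Calabi--Yau threefold. Suppose that a linear
space of codimension four meets $X'$ scheme-theoretically in a smooth
curve of degree $d$ and genus $\gamma$. If
$\delta=\deg X'-3d+2\gamma-2$ is positive, then the projection from this
space has degree $\delta$ on $X'$.
\end{lemma}

\begin{proof}
Blow up the curve, with exceptional divisor $E$. The projection becomes a
morphism defined by $H-E$, where $H$ is the hyperplane class. We have
$H^2E=0$, $HE^2=-d$ and $E^3=2-2\gamma$, so $(H-E)^3=\delta$.
\end{proof}

\begin{lemma}\label{lem:lift-line}
Let $P$ be a $\PP^1$-bundle over a smooth projective curve. Suppose that
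$P\to Z$ is a morphism with two-dimensional image, and that $-K_Z$ has
degree one on the fibers of $P$. Then some fiber of $P$ lifts to $X$.
\end{lemma}

\begin{proof}
The direct image of the pull-back of $-K_Z$ is a rank-two bundle $\cE$ on
the curve, with $\deg\cE=(-K_Z)^2\cdot P>0$. The section $g$ defines a
section of $\Sym^2\cE$. Its discriminant is a section of
$(\det\cE)^{\otimes2}$, so it has a zero. On the corresponding fiber $g$
is a square, and a square root gives the lift.
\end{proof}

\subsection{The seventeen irrational families}

\begin{proposition}\label{prop:four}
For the families \eqref{eq:nine}, we have $\irr(Z)\leq2$, and hence
$\irr(X)\leq4$.
\end{proposition}

\begin{proof}
The members of 1.12, 2.8 and 3.1 are double covers of rational threefolds.
Those of 1.7, 1.13 and 2.11 are birational to a cubic, which we project
from one of its points.

In the other three cases, $Z$ is a general quadric section of a fourfold
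that has a dominant rational map to a rational threefold, with lines as
general fibers. This map has degree two on $Z$. For 2.6, use
$\PP^2\times\PP^2\dashrightarrow\PP^2\times\PP^1$. For 1.5, restrict
\eqref{eq:grassmann} to a section of $\Gr(2,5)$ by two hyperplanes. For
1.4, the fourfold is a smooth intersection of two quadrics in $\PP^6$. It
contains a finite, nonzero number of planes \cite{Reid}, and we project
from one of them.
\end{proof}

\begin{proposition}\label{prop:three}
For the families \eqref{eq:eight}, we have $\irr(X)\leq3$.
\end{proposition}

\begin{proof}
In family 1.1, the section $g$ is a quadratic form on $\PP^3$, and $X$ is
a double cover of the quadric threefold $y^2=g$.

In family 1.2, the threefold $X\subset\PP^5$ has degree eight. The lines
on $Z$ sweep out a surface, so $X$ contains a line by
Lemma~\ref{lem:lift-line}. By Lemma~\ref{lem:projection}, the projection
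from this line has degree $8-3-2=3$.

In family 1.3, the threefold $X\subset\PP^6$ is cut out by two quadrics,
whose intersection is smooth, and by a general cubic not involving $y$.
Take a plane contained in the two quadrics. It avoids the vertex of the
cone, so it meets $X$ in a smooth plane cubic. The projection from this
plane has degree $12-9=3$.

In family 1.11, write $Z$ as $z^2=f(x,w)$, where $x=(x_0,x_1,x_2)$, the
variables $w,z$ have weights $2,3$, and $f$ contains $w^3$. We may write
$g=w^2+qw+r+\ell z$, with $\ell,q,r$ forms in $x$. Put $u=y-w$. Then
$\ell z=u^2+(2u-q)w-r$ on $X$, and so
\[
 \bigl(u^2+(2u-q)w-r\bigr)^2=\ell^2f(x,w).
\]
This equation is cubic in $w$. Hence the map
$[x:u]:X\dashrightarrow\PP(1,1,1,2)$ is dominant of degree at most three.

In families 2.1, 2.2, 2.3 and 2.5, there is a fibration $Z\to\PP^1$ in del
Pezzo surfaces of degree $1$, $2$, $2$ and $3$ respectively. Let $S$ be
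its generic fiber over $F=\C(\PP^1)$. The generic fiber $X_F$ of $X$ is a
smooth K3 surface. It suffices to find a dominant map of degree at most
three from $X_F$ to an $F$-rational surface.

If $S$ has degree one, write it as $z^2=f(x_0,x_1,w)$ in $\PP(1,1,2,3)$.
Then $g=cw+q(x_0,x_1)$, and $c\neq0$ because the branch curve is smooth.
Eliminating $w$ shows that $[x_0:x_1:y]$ has degree two.

If $S$ has degree two, write it as $z^2=f(x)$ in $\PP(1,1,1,2)$, so that
$g=cz+q(x)$. If $c=0$, then $X_F$ is a double cover of the smooth quadric
$y^2=q$, which is $F$-rational by Tsen's theorem. If $c\neq0$, then $X_F$
is the quartic surface $(y^2-q)^2=c^2f$. The projection from an $F$-point
of it has degree three, so we need a section of $X\to\PP^1$. Now $Z$
contains a complete one-dimensional family of sections of anticanonical
degree one. In family 2.3 these are the fibers of the exceptional divisor.
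In family 2.2 they are the components of the singular fibers of the conic
bundle $Z\to\PP^2$. One of them lifts to $X$ by Lemma~\ref{lem:lift-line}.

If $S$ has degree three, then $X_F\subset\PP^4_F$ is the intersection of a
cubic with the quadric $y^2=g$. For a smooth closed fiber $S_0$ of $Z$,
the divisor $-3K_Z-S_0$ is ample. By Kodaira vanishing, $g$ restricts to a
general quadric on $S_0$, so the quadric $y^2=g$ over $F$ is smooth. By
Tsen's theorem, applied twice, it contains a line over $F$. The fibers of
the projection of the quadric from this line are lines. Since $X_F$ is not
uniruled, the projection is dominant on $X_F$, of degree at most three.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the families \eqref{eq:nine}, combine Theorem~\ref{thm:lower} with
Proposition~\ref{prop:four}. The families \eqref{eq:eight} are treated in
Proposition~\ref{prop:three}. In all other families $Z$ is rational, so
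$\irr(X)\leq2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ci}]
By Theorem~\ref{thm:lower}, it remains to find maps of degree at most
four. For type $(4,4)$, project to $\PP^3$ by the coordinates of weight
one. For type $(3,4)$, write the equations as $\ell y=c$ and $y^2+qy=f$.
Then $X$ is birational to the sextic $c^2+cq\ell=f\ell^2$ in $\PP^4$,
which is singular along $\ell=c=0$. The sextic is not a cone, since $X$ is
not uniruled. So the projection from a singular point is dominant, of
degree at most four.

For type $(2,2,2,2)$, it suffices to find a linear space
$\Lambda\simeq\PP^3$ meeting $X$ in a smooth elliptic quartic, since
Lemma~\ref{lem:projection} then gives the degree $16-12=4$. The existence
of such curves is known \cite{Knutsen}; here is a direct check.

Consider the irreducible variety of tuples $(\Lambda,Q_1,\dots,Q_4,\tau)$,
where the $Q_i$ are quadratic forms, $Q_1$ and $Q_2$ vanish on $\Lambda$,
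and $\tau\in\operatorname{GL}_4$. We show that the map sending a tuple to
$\tau\cdot(Q_1,\dots,Q_4)$ is dominant. Use coordinates $x_i,y_i$ with
$0\leq i\leq3$, choose distinct scalars $\lambda_i$, and take $\tau=1$,
$\Lambda=\{y_0=\dots=y_3=0\}$ and
\[
 Q_1=\sum x_iy_i,\quad Q_2=\sum\lambda_ix_iy_i,\quad
 Q_3=\sum x_i^2,\quad Q_4=\sum\lambda_i^2x_i^2 .
\]
The cokernel of the differential is a quotient of the space of pairs
$(f,f')$ of quadratic forms in $x$. Moving $\Lambda$ gives the relations
$(x_ix_j,\lambda_ix_ix_j)$ for all $i,j$. The quotient by these relations
is identified with $\C^4$ by
$(f,f')\mapsto(\lambda_if_{ii}-f'_{ii})_i$, where $f_{ii}$ is the
coefficient of $x_i^2$ in $f$. Moving $\tau$ gives the relations $(Q_a,0)$
and $(0,Q_a)$ for $a=3,4$. Up to sign, their images are the vectors
$(\lambda_i^m)_i$ with $0\leq m\leq3$, which form a basis of $\C^4$. So
the differential is surjective. A general $X$ therefore comes from a
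general tuple, and then $X\cap\Lambda=\{Q_3=Q_4=0\}\cap\Lambda$ is a
smooth elliptic quartic.
\end{proof}

\end{document}
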